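\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}[1]{\langle #1\rangle}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The rank of $\mm{3,3,m}$ and larger formats]
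{The rank of $3\times3$ by $3\times m$ matrix multiplication is $6m+o(m)$
if and only if the field is infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tomar recently showed that the matrix multiplication tensor $\mm{3,3,3}$ has rank $23$ over $\F_2$. We consider all formats $\mm{l,n,m}$ with $l,n\ge3$ over all fields and prove that the rank is at least $(l+n)m+l+n-4$. This raises the lower bound for $4\times4$ matrices from $34$ to $36$, and that for $5\times5$ matrices from $53$ to $56$. Over every infinite field the coefficient $l+n$ is optimal: an algorithm based on the Leibniz rule uses $(l+n)m+o(m)$ multiplications. Over every finite field the optimal coefficient is strictly larger. Hence the rank of $\mm{3,3,m}$ depends on the field for large $m$, and algorithms with rational coefficients are then shorter than all algorithms with integer coefficients. The proofs use no computation. They do not improve the known bounds for $\mm{3,3,3}$ itself.
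\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\mm{l,n,m}$ be the tensor of the product of an $l\times n$ and an $n\times m$ matrix, and let $R_K(\mm{l,n,m})$ be its rank over $K$, the least number of multiplications in a bilinear algorithm \cite{BCS97}. The rank does not depend on the order of $l,n,m$. After a series of improvements by C.~Wang \cite{Wan26}, S.~Yang et al.\ \cite{SY26}, Rudich and Rousseau \cite{RR26} and others, Tomar proved by a large computation that $R_{\F_2}(\mm{3,3,3})=23$ \cite{Tom26}. That computation is specific to one field and one format.

For larger formats the general bounds are due to Bl\"aser. He proved the bound $(l+n-1)m+l+n-3$ \cite{Bla99a} and raised it by one for $m\ge l=n\ge3$ \cite{Bla03}. For square matrices he also proved the bound $\frac52n^2-3n$ \cite{Bla99b}, which Landsberg improved for large $n$ \cite{Lan14}. When one dimension is $2$ there has been recent progress over all fields. Shitov showed that $R_K(\mm{2,2,m})\ge 7m/2$ \cite{Shi26}. J.~Yang \cite{JY26} and Tsyganov et al.\ \cite{TPSR26} showed that $R_K(\mm{2,3,m})>24m/5$, and J.~Yang that $R_K(\mm{2,n,m})\ge(n+2)m+n-3$ for $m\ge n\ge4$. These results and Smirnov's algorithm of length $40$ for $\mm{3,3,6}$ \cite{Smi13} place $\lim R_{\mathbb Q}(\mm{3,3,m})/m$ between $29/5$ and $20/3$. We show that it equals $6$.

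\begin{theorem}\label{thm:main}
Let $l,n\ge3$.
\begin{enumerate}[label=(\alph*)]
\item For every field $K$ and every $m\ge1$,
\[
R_K(\mm{l,n,m})\ge(l+n)m+l+n-4 .
\]
\item If $K$ is infinite, then $R_K(\mm{l,n,m})=(l+n)m+O_{l,n}\bigl(m^{1-1/(ln-1)}\bigr)$.
\item If $K$ is finite, there is a constant $c>0$ such that $R_K(\mm{l,n,m})\ge(l+n+c)m$ for all $m$. Over $\F_2$ we have
\[
R_{\F_2}(\mm{3,3,m})\ge\bigl(6+\tfrac{3}{631}\bigr)m,\qquad
R_{\F_2}(\mm{n,n,m})\ge\tfrac{24}{11}(1-2^{-n})\,nm .
\]
\end{enumerate}
\end{theorem}

For square matrices part (a) reads $R_K(\mm{n,n,n})\ge2n^2+2n-4$, which exceeds the bounds above for $4\le n\le8$. Table~\ref{tab:small} lists some small formats.

\begin{table}[ht]
\caption{Lower bounds for small formats. The earlier bounds are the best we know. They come from \cite{Bla03,JY26,TPSR26,Tom26} and the substitution inequality $R_K(\mm{l+1,n,m})\ge R_K(\mm{l,n,m})+m$.}\label{tab:small}
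\centering\small
\begin{tabular}{@{}lccc@{}}
\toprule
format & earlier, all fields & earlier, $\F_2$ & Theorem~\ref{thm:main}(a), all fields\\
\midrule
$\mm{3,3,4}$ & 24 & 26 & 26\\
$\mm{3,3,5}$ & 30 & 30 & 32\\
$\mm{3,3,6}$ & 36 & 36 & 38\\
$\mm{3,4,4}$ & 29 & 30 & 31\\
$\mm{4,4,4}$ & 34 & 34 & 36\\
$\mm{5,5,5}$ & 53 & 53 & 56\\
$\mm{6,6,6}$ & 76 & 76 & 80\\
\bottomrule
\end{tabular}
\end{table}

By reduction modulo $2$, a lower bound over $\F_2$ holds for algorithms with integer coefficients. This is how $R_{\mathbb Z}(\mm{3,3,3})=23$ is obtained in \cite{Tom26}. One may hope that the rank of a matrix multiplication tensor over $\F_2$ is also its rank over $\mathbb Q$, or over all fields. Parts (b) and (c) show that this is false in general.

\begin{corollary}\label{cor:fields}
Let $l,n\ge3$. For all sufficiently large $m$ and every infinite field $K$,
\[
R_{\mathbb Z}(\mm{l,n,m})\ge R_{\F_2}(\mm{l,n,m})>R_K(\mm{l,n,m}).
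\]
\end{corollary}

We know of no earlier proof that the rank of a matrix multiplication tensor depends on the field.

We have not been able to decide whether $R_K(\mm{3,3,3})=23$ for every field. For this format part (a) gives only $20$. The bound $21$ over every field is the subject of a manuscript of October 2026, which we know only through its title in the bibliography of \cite{Per26}.

\subsection*{The method}
We divide the first factors of a decomposition by their values at a matrix $X_0$ of rank one. The other first inputs then act as commuting diagonal operators. Two tangent directions to the variety of matrices of rank one give a commutator identity. It shows that at least $(l+n)m$ terms do not vanish at $X_0$, up to a correction for inputs that only the vanishing terms detect (Section~\ref{sec:pivot}). We therefore choose $X_0$ in a component of the zero set of as many first factors as possible. Section~\ref{sec:strata} shows that the vanishing terms outweigh the correction by at least the codimension of this component. If the component is a surface we obtain part (a). Otherwise it is of one of three kinds, and for each kind the commutator bound can be improved (Sections~\ref{sec:kinds} and~\ref{sec:proof}). The algorithm is given in Section~\ref{sec:upper}, which can be read independently, and finite fields are treated in Section~\ref{sec:finite}.

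\subsection*{Relation to earlier work}
Commutator bounds go back to Strassen \cite{Str83}, and Bl\"aser combined them with inputs at which many first factors vanish \cite{Bla99b}. The normalization at a generic matrix of rank one is due to Shitov \cite{Shi26}, and Section~\ref{sec:pivot} extends his argument, as presented in \cite{JY26}. The eigenvector argument in Lemma~\ref{lem:block} follows \cite{JY26,TPSR26}, and the last step of Lemma~\ref{lem:finite} adapts a dimension count from \cite{JY26}. The split flattening and the analysis of its equality case come from \cite{SY26}. The idempotents in Section~\ref{sec:finite} are analogous to the Gram form of \cite{Tom26}. Lotti and Romani proved a counterpart of part (b) for exponents, namely $\omega(1,1,k)-k\to1$ \cite{LR83}. To our knowledge the analysis of components in Sections~\ref{sec:strata}--\ref{sec:proof}, the algorithm and the bounds of part (c) are new.

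\section{Preliminaries}\label{sec:prelim}

Extending the field does not increase the rank, so in Sections~\ref{sec:prelim}--\ref{sec:proof} we take $K$ algebraically closed.

\subsection{The tensor}
Let $X\in K^{l\times n}$, $Y\in K^{n\times m}$ and $Z\in K^{m\times l}$. A \emph{decomposition of length $r$} is an identity
\[
\tr(XYZ)=\sum_{t=1}^r a_t(X)\,b_t(Y)\,c_t(Z)
\]
with linear forms $a_t(X)=\tr(A_tX)$, $b_t(Y)=\tr(B_tY)$ and $c_t(Z)=\tr(C_tZ)$. We call the $A_t\in K^{n\times l}$ the \emph{first factors}. For $u\in K^l$ and $x\in K^n$ we have $a_t(ux\tp)=x\tp A_tu$. The identity is equivalent to
\begin{equation}\label{eq:YZ}
YZ=\sum_t b_t(Y)c_t(Z)A_t .
\end{equation}
The \emph{support} of $X$ is $\supp X=\{t:a_t(X)\ne0\}$, and those of $Y$ and $Z$ are defined by $b_t$ and $c_t$. A nonzero matrix has nonempty support. If $X$ and $Y$ have disjoint supports, then $XY=0$. If $X$ and $Z$ do, then $ZX=0$.

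\subsection{Symmetries}
We may change bases in $K^l$, $K^n$ and $K^m$. The \emph{transposition} $(X,Y,Z)\mapsto(X\tp,Z\tp,Y\tp)$ also preserves $\tr(XYZ)$. It exchanges $l$ with $n$, $u$ with $x$, and $Y$ with $Z$.

\subsection{Three tools}
If $E_1$ and $E_2$ are subspaces of two dual spaces of dimension $e$, and the pairing has rank $p$ on $E_1\times E_2$, then Sylvester's inequality gives
\begin{equation}\label{eq:syl}
e\ge\dim E_1+\dim E_2-p .
\end{equation}
We call a subspace of one argument of a trilinear form \emph{null} if the form vanishes whenever that argument lies in the subspace. The next lemma is the substitution method, and it applies to each of the three arguments.

\begin{lemma}\label{lem:sub}
Let a trilinear form be written as $\sum_ta_tb_tc_t$, and suppose that certain $c_t$ are linearly independent on a null subspace. Then the corresponding terms can be deleted by changing only the remaining $c_t$.
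\end{lemma}

\begin{proof}
There is a linear map $\pi$ into the null subspace such that the chosen $c_t$ vanish at $Z+\pi(Z)$ for all $Z$. Replace $Z$ by $Z+\pi(Z)$.
\end{proof}

\begin{lemma}[compare \cite{SY26}]\label{lem:split}
$\sum_t\rk A_t\ge lnm$. If equality holds, $l=n$, and $\mu$ of the first factors are equal to $I$, then $n\mu\le m$.
\end{lemma}

\begin{proof}
The bilinear form $\Phi(u\otimes Y,x\otimes Z)=x\tp YZu$ is nondegenerate of rank $lnm$. Write each $A_t$ as a sum of $\rk A_t$ matrices $qp\tp$, using $I=\sum_he_he_h\tp$ for the identity. Then $\Phi$ is a sum of $\sum_t\rk A_t$ products $f_\alpha\otimes g_\alpha$, where $f_\alpha(u\otimes Y)=(p\tp u)b_t(Y)$ and $g_\alpha(x\otimes Z)=(x\tp q)c_t(Z)$. This proves the inequality.

In case of equality the $g_\alpha$ are linearly independent. The vector $\xi_\alpha=\sum_he_h\otimes qe_h\tp C_t$ satisfies $\Phi(\xi_\alpha,\cdot)=g_\alpha$, so $f_\beta(\xi_\alpha)=\delta_{\alpha\beta}$. If $f_\beta$ is given by $p$ and $b_s$, then $f_\beta(\xi_\alpha)=p\tp C_tB_sq$. Hence $C_tB_s=\delta_{ts}I$ whenever $A_t=A_s=I$. Thus the identity matrix of size $n\mu$ factors through $K^m$.
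\end{proof}

\section{A first input of rank one}\label{sec:pivot}

Fix $X_0=ux\tp\ne0$. Let $\Omega=\supp X_0$, let $N$ be its complement, and put
\begin{align*}
V&=\{Y:x\tp Y=0\}, & V_0&=\{Y:\supp Y\subseteq N\}, & i&=\dim V_0,\\
W&=\{Z:Zu=0\}, & W_0&=\{Z:\supp Z\subseteq N\}, & j&=\dim W_0 .
\end{align*}
Then $V_0\subseteq V$ and $W_0\subseteq W$. On $K^\Omega$ we use the nondegenerate symmetric form $\langle f,g\rangle=\sum_{t\in\Omega}a_t(X_0)f_tg_t$. Let $\beta Y=(b_t(Y))_{t\in\Omega}$ and $\gamma Z=(c_t(Z))_{t\in\Omega}$. The maps $\beta$ and $\gamma$ have kernels $V_0$ and $W_0$, and we denote their images by $\cB$ and $\cC$. For $X$ with $\supp X\subseteq\Omega$ let $\theta_X$ be the diagonal operator with entries $a_t(X)/a_t(X_0)$. These operators commute, they are self-adjoint, and
\begin{equation}\label{eq:theta}
\langle\theta_X\beta Y,\gamma Z\rangle=\tr(XYZ).
\end{equation}
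Taking $X=X_0$ shows that $\cB\cap\cC^\perp=\beta V$ and $\cC\cap\cB^\perp=\gamma W$. Hence
\[
\cE=\cC^\perp/\beta V\qquad\text{and}\qquad\cE'=\cB^\perp/\gamma W
\]
are dual spaces. We write their dimension as $m+\eps$. Since $\dim\cC=lm-j$ and $\dim\beta V=(n-1)m-i$,
\begin{equation}\label{eq:Omega}
|\Omega|=(l+n)m+\eps-i-j .
\end{equation}

A \emph{tangent pair} is a pair $(u',x')$ for which $X'=u'x\tp+u{x'}\tp$ has support in $\Omega$. Choose $x^*$ and $u^*$ with $x\tp x^*=u\tp u^*=1$. For a tangent pair, $Y\in V$ and $Z\in W$ put
\[
\sigma Y=\theta_{X'}\beta Y-\beta(x^*{x'}\tp Y),\qquad
\rho Z=\theta_{X'}\gamma Z-\gamma(Zu'{u^*}\tp).
\]
By \eqref{eq:theta} we have $\sigma Y\in\cC^\perp$ and $\rho Z\in\cB^\perp$. We regard $\sigma$ and $\rho$ as maps $V\to\cE$ and $W\to\cE'$.

\begin{lemma}\label{lem:comm}
Let $(u_1,x_1)$ and $(u_2,x_2)$ be tangent pairs, with matrices $X_1,X_2$ and maps $\sigma_1,\rho_1,\sigma_2,\rho_2$. For $Y\in V$ and $Z\in W$,
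\begin{align}
\langle\sigma_1Y,\rho_2Z\rangle&=\langle\theta_{X_1}\theta_{X_2}\beta Y,\gamma Z\rangle-x_1\tp YZu_2,\label{eq:half}\\
\langle\sigma_1Y,\rho_2Z\rangle-\langle\sigma_2Y,\rho_1Z\rangle&=x_2\tp YZu_1-x_1\tp YZu_2 .\label{eq:comm}
\end{align}
If $u,u_1,u_2$ are linearly independent and so are $x,x_1,x_2$, then $\eps\ge0$.
\end{lemma}

\begin{proof}
As $\sigma_1Y\in\cC^\perp$, the left side of \eqref{eq:half} equals
\[
\langle\sigma_1Y,\theta_{X_2}\gamma Z\rangle=\langle\theta_{X_1}\theta_{X_2}\beta Y,\gamma Z\rangle-x_1\tp YZX_2x^* ,
\]
and $ZX_2x^*=Zu_2$. Exchanging the indices and subtracting gives \eqref{eq:comm}. Under the independence hypothesis the right side of \eqref{eq:comm} is a form of rank $2m$ on $V\times W$. The left side has rank at most $2(m+\eps)$.
\end{proof}

\section{Strata}\label{sec:strata}

We regard the $a_t$ as forms of bidegree $(1,1)$ on $\PP^{l-1}\times\PP^{n-1}$, with coordinates $(u,x)$ and projections $\pi_1,\pi_2$.

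\begin{definition}
A \emph{stratum} is an irreducible component of the common zero set of some of the $a_t$. An irreducible subvariety $\cX$ is \emph{wide} if $d_1=\dim\pi_1\cX$ and $d_2=\dim\pi_2\cX$ are both at least $2$.
\end{definition}

The whole product is a wide stratum. In this section and the next, $\cX$ is a wide stratum of dimension $d$, and we apply Section~\ref{sec:pivot} at a general point $(u,x)$ of $\cX$. Then $N$ is the set of $t$ for which $a_t$ vanishes on $\cX$, and $\cX$ is a component of the zero set of these $a_t$. Put
\[
S=\operatorname{span}\{A_t:t\in N\},\qquad L_u=\{x'\in K^n:{x'}\tp Su=0\}.
\]

\subsection{General points}

\begin{lemma}\label{lem:general}
The following statements and their transposes hold at a general point of $\cX$.
\begin{enumerate}[label=(\alph*)]
\item The fibre of $\cX$ over $u$ is $\PP(L_u)$. In particular $\dim L_u=d-d_1+1$.
\item The tangent pairs $(u',x')$ form a space of dimension at least $d+2$, and their components $u'$ form a space of dimension at least $d_1+1$.
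\item If $Y$ and $X$ have disjoint supports and the row space of $X$ contains $x\tp$, then $\tilde x\tp Y=0$ for all $\tilde x\in\pi_2\cX$.
\end{enumerate}
In particular $\eps\ge0$.
\end{lemma}

\begin{proof}
(a) Consider the open subset of $\pi_1\cX$ on which $\dim L_u$ is minimal. The union of the sets $\{u\}\times\PP(L_u)$ over this subset is irreducible, contains a dense subset of $\cX$, and lies in the zero set of $S$. Its closure is therefore $\cX$.

(b) The tangent pairs contain the tangent space at $(u,x)$ of the affine cone over $\cX$ in $K^l\times K^n$, which has dimension $d+2$. Those with $u'=0$ form the space $0\times L_u$. Now use (a).

(c) For a set $\Sigma$ of indices let $Q_\Sigma$ be the span of the columns of all $Y$ with support in $\Sigma$. There are finitely many $\Sigma$, so we may assume that $x\perp Q_\Sigma$ holds only if all of $\pi_2\cX$ is orthogonal to $Q_\Sigma$. For $\Sigma=\supp Y$ we have $XQ_\Sigma=0$, and hence $x\perp Q_\Sigma$.

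Finally, by (b) and its transpose, two general tangent pairs satisfy the independence hypothesis of Lemma~\ref{lem:comm}.
\end{proof}

\subsection{The vanishing terms}
The codimension of $\cX$ is $l+n-2-d$. Define $\eta$ by $|N|-i-j=l+n-2-d+\eta$. Then \eqref{eq:Omega} becomes
\begin{equation}\label{eq:count}
r=(l+n)m+(l+n-2-d)+\eps+\eta .
\end{equation}

\begin{lemma}\label{lem:eta}
We have $\eta\ge0$. If $i+j>0$, then $\eta\ge\min(l,n)-2$.
\end{lemma}

\begin{proof}
Let the columns of the matrices in $V_0$ span $Q\subseteq K^n$, and let their rows span a space of dimension $h$. Let the rows of the matrices in $W_0$ span $P\subseteq K^l$, and let their columns span a space of dimension $h'$. Put $k=\dim Q$ and $k'=\dim P$. After a transposition we may assume $h\ge h'$. With $g=\max(k,h)$ we then have $j\le k'h'\le k'g$.

On $\cX$ we have $u\perp P$ and $x\perp Q$. As $\cX$ is wide, $k'\le l-3$ and $k\le n-3$. Let $s$ be the dimension of the restriction of $S$ to $P^\perp\otimes Q^\perp$. Then $\cX$ is a component of the zero set of $s$ forms on $\PP(P^\perp)\times\PP(Q^\perp)$, so
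\begin{equation}\label{eq:codim}
l+n-2-d\le s+k+k'.
\end{equation}

Let $F$ be the restriction of $\tr(XYZ)$ to $Y\in V_0$. It is the sum of the terms in $N$, and the space $\{X:XQ=0\}$ is null for it. By \eqref{eq:YZ}, $S$ contains all matrices with rows in $P$. These vanish on $P^\perp\otimes Q^\perp$, so the restriction of $S$ to the null space has dimension at least $s+k'(n-k)$. Lemma~\ref{lem:sub} gives $|N|\ge s+k'(n-k)+R(F)$, where $R(F)$ is the rank of $F$.

Take a shortest decomposition of $F$. Its first factors span at least $(l-1)k$ dimensions on the matrices $X$ with zero first row. These matrices become null when we restrict $Z$ to its first column. After this restriction no nonzero $Y\in V_0$ is null, so at least $i$ terms are still needed. Hence $R(F)\ge(l-1)k+i$ by Lemma~\ref{lem:sub}. Restricting $X$ to its first row instead gives $R(F)\ge(l-1)h+i$ in the same way. Altogether
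\[
|N|\ge s+k'(n-k)+(l-1)g+i .
\]
With \eqref{eq:codim}, $j\le k'g$ and $k\le g$ we obtain $\eta\ge2k'+(l-2-k')g\ge0$. If $i+j>0$, then $g\ge h\ge1$ and $\eta\ge l-2$.
\end{proof}

By \eqref{eq:count}, Theorem~\ref{thm:main}(a) follows once we find a wide stratum with $\eps+\eta\ge d-2$.

\section{Three kinds of strata}\label{sec:kinds}

\subsection{Singular blocks}

\begin{lemma}\label{lem:block}
Suppose that a general point of $\cX$ lies on a product of two lines contained in $\cX$ on which every $a_t$, as a $2\times2$ matrix, has rank at most one. Then $\eps\ge2$.
\end{lemma}

\begin{proof}
Let the lines be spanned by $u,u_1$ and by $x,x_2$. The matrices $X_1=u_1x\tp$, $X_2=ux_2\tp$ and $X_3=u_1x_2\tp$ have support in $\Omega$, and the rank condition says that $\theta_{X_1}\theta_{X_2}=\theta_{X_3}$. For the tangent pairs $(u_1,0)$ and $(0,x_2)$, equation \eqref{eq:half} gives
\[
\langle\sigma_1Y,\rho_2Z\rangle=x_2\tp YZu_1 .
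\]
This form has rank $m$, and its kernels are $V_1=\{Y\in V:x_2\tp Y=0\}$ and $W_1=\{Z\in W:Zu_1=0\}$. Hence \eqref{eq:syl}, applied to $\sigma_1V$ and $\rho_2W$, gives $\eps\ge\dim\sigma_1V_1+\dim\rho_2W_1$. By transposition it suffices to show that $\sigma_1V_1\ne0$.

Otherwise, for each $Y\in V_1$ there is $Y^+\in V$ with $\theta_{X_1}\beta Y=\beta Y^+$. Applying $\theta_{X_2}$ and \eqref{eq:theta} gives $X_2Y^+=X_3Y=0$, so $Y^+\in V_1$. Thus $\beta V_1$ is invariant under the diagonal operator $\theta_{X_1}$. It follows that $V_1$ is spanned by matrices $Y$ with $\theta_{X_1}\beta Y=\lambda\beta Y$ for some $\lambda\in K$. The support of such a $Y$ is disjoint from that of $(u_1-\lambda u)x\tp$. By Lemma~\ref{lem:general}(c), every $\tilde x\in\pi_2\cX$ annihilates $V_1$ and so lies in the span of $x$ and $x_2$. This contradicts $d_2\ge2$.
\end{proof}

\subsection{The flag variety}

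\begin{lemma}\label{lem:flag}
Suppose that $\cX=\{(u,x)\in\PP^2\times\PP^2:x\tp u=0\}$, where both planes are spanned by the first three basis vectors. Suppose also that for each $t\in\Omega$ the leading $3\times3$ block of $A_t$ differs from a scalar matrix by a matrix $q_tp_t\tp$ of rank one. Then $\eps+\eta\ge1$.
\end{lemma}

\begin{proof}
Assume $\eps=\eta=0$. Then $i=j=0$ by Lemma~\ref{lem:eta}, and $|\Omega|=(l+n)m$. Restrict $X$ to the span of $\cX$, which consists of the $3\times3$ matrices of trace zero. The terms in $N$ vanish. The space $V_3$ of matrices $Y$ whose first three rows are zero becomes null, and so does the space $W_3$ of matrices $Z$ whose first three columns are zero. Choose $(n-3)m$ coordinates onto which $\beta V_3$ projects bijectively. No nonzero vector of $\gamma W_3$ is supported on them, because $\gamma W_3\perp\beta V_3$. By Lemma~\ref{lem:sub} we can therefore delete these terms and then $(l-3)m$ more. Restricting $Y$ and $Z$ to the format $\mm{3,3,m}$, we obtain an identity
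\begin{equation}\label{eq:flag}
x\tp YZu+(x\tp u)M(Y,Z)=\sum_{t=1}^{6m}(x\tp q_t)(p_t\tp u)\,b_t(Y)c_t(Z)
\end{equation}
for all $u,x\in K^3$, with new forms $b_t,c_t$ and a bilinear form $M$. Let $\mu=\rk M$. Moving $M$ to the right side gives a decomposition of $\mm{3,3,m}$ with $6m$ first factors of rank one and $\mu$ first factors equal to $I$. By Lemma~\ref{lem:split} we have $\mu\ge m$, and $\mu=m$ is impossible. So $\mu>m$.

Now let $E_1,E_2\subseteq K^{6m}$ be the images of the linear maps
\[
x\otimes Y\mapsto\bigl((x\tp q_t)b_t(Y)\bigr)_t,\qquad u\otimes Z\mapsto\bigl((p_t\tp u)c_t(Z)\bigr)_t ,
\]
and let $p$ be the rank of the standard pairing on $E_1\times E_2$. Let $B_0$ and $C_0$ be the left and right kernels of $M$, of dimension $3m-\mu$. Let the rows of the matrices in $B_0$ span a space of dimension $h$, and the columns of those in $C_0$ one of dimension $h'$. As a form in $x\otimes Y$ and $u\otimes Z$, the left side of \eqref{eq:flag} is the pullback of the standard pairing on $K^m\oplus(K^3\otimes K^\mu)$ under two maps of ranks $3\mu+h$ and $3\mu+h'$. Hence $p\ge3\mu+h+h'-m$ by \eqref{eq:syl}.

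Fix $x$ with $x\tp q_t\ne0$ for all $t$. The first map above is injective on the tensors $x\otimes Y$, since $b_t(Y)=0$ for all $t$ implies $XY=0$ for all $X$ of trace zero. If $Y\in B_0$ and $x\tp Y=0$, the image of $x\otimes Y$ is orthogonal to $E_2$. Thus $\dim E_1\ge p+3m-\mu-h$, and likewise $\dim E_2\ge p+3m-\mu-h'$. By \eqref{eq:syl},
\[
6m\ge p+6m-2\mu-h-h'\ge5m+\mu ,
\]
which contradicts $\mu>m$.
\end{proof}

\subsection{A generically finite projection}

\begin{lemma}\label{lem:finite}
Suppose that $m\ge2$, $d\in\{3,4\}$, $\max(d_1,d_2)=d$ and $\min(d_1,d_2)\ge d-1$. Then $\eps+\eta\ge d-2$.
\end{lemma}

\begin{proof}
Assume $\eps+\eta\le d-3$. Since $l,n\ge d$, Lemma~\ref{lem:eta} gives $i=j=0$. In steps (i)--(iii) we fix a tangent pair with $u'\notin Ku$ and $x'\notin Kx$, with matrix $X'$ and maps $\sigma,\rho$. Put
\[
V_1=\{Y\in V:{x'}\tp Y=0\},\quad W_1=\{Z\in W:Zu'=0\},\quad
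V_2=V_1\cap\ker\sigma,\quad W_2=W_1\cap\ker\rho .
\]

(i) \emph{The numbers $\alpha=\dim V_1/V_2$ and $\alpha'=\dim W_1/W_2$ are at most $\eps$.} Let $D$ be the space of $\zeta\in K^m$ such that ${x''}\tp Y\zeta=0$ for all $Y\in V_2$ and all tangent pairs $(u'',x'')$, and let $\kappa=\dim D$. The $x''$ span at least $d_2-1$ dimensions modulo $x$ and $x'$, so $\alpha\ge(d_2-1)\kappa$. By \eqref{eq:comm}, every $Z\in\ker\rho$ satisfies $Zu'\in D$, so $W_2$ has codimension at most $\kappa$ in $\ker\rho$. In $W$ the codimension of $W_2$ is $m+\alpha'$ and that of $\ker\rho$ is at most $m+\eps$. Hence $\alpha'\le\eps+\kappa$. Transposition gives an integer $\kappa'\ge0$ with the corresponding properties, so that
\[
(d_2-1)\kappa\le\alpha\le\eps+\kappa',\qquad(d_1-1)\kappa'\le\alpha'\le\eps+\kappa .
\]
If $d=3$, then $\eps=0$ and the two coefficients are at least $1$ and $2$ in some order. If $d=4$, then $\eps\le1$ and they are at least $2$ and $3$. In both cases $\kappa=\kappa'=0$.

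(ii) \emph{The space $S_0=\{A\in S:Au=0,\ x\tp A=0\}$ has dimension less than $l-2-\eps$.} The space of tangent pairs has dimension $l+n-\dim S+\dim S_0$. This is at most $l+\dim L_u=l+d-d_1+1$. Since $\dim S\le|N|=l+n-2-d+\eta$, we get $\dim S_0\le l-1-d_1+\eta$. The claim follows from $\eps+\eta\le d-3\le d_1-2$.

(iii) \emph{For $v\in K^n$ put $\cB_v=\{\beta(vz\tp):z\in K^m\}$. If $x\tp v=0$ and $X'v=0$, then}
\begin{equation}\label{eq:growth}
\dim(\cB_v+\theta_{X'}\cB_v)\le m+\eps .
\end{equation}
Let $Y=vz\tp\in V_2$ and $Z=\zeta y\tp\in W_2$. There are unique $Y^+\in V$ and $Z^+\in W$ with $\theta_{X'}\beta Y=\beta Y^+$ and $\theta_{X'}\gamma Z=\gamma Z^+$. By \eqref{eq:theta} we have $\tr(XY^+Z)=\tr(XYZ^+)$ for all $X$ annihilated by $S$. Hence $Y^+Z-YZ^+$ lies in $S$, and therefore in $S_0$. For fixed $Y$ and $\zeta$ this matrix is linear in $y$, and by (i) the vector $y$ ranges over a space of dimension at least $l-2-\eps$. By (ii) the matrix is zero for some $y\ne0$, which gives $Y^+\zeta\in Kv$. As $\zeta$ is arbitrary, $\theta_{X'}\beta Y\in\cB_v$. By (i) this holds for all $z$ in a subspace of codimension at most $\eps$, which proves \eqref{eq:growth}.

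(iv) Let $T$ be the space of the matrices $X'$ of all tangent pairs. It has dimension at least $d+1$. The pairs $(X',v)\in T\times x^\perp$ with $X'v=0$ are the zeros of the bilinear form ${x'}\tp v$, which has rank at least $2$. They form an irreducible variety, and \eqref{eq:growth} is a closed condition that holds on a nonempty open subset. So it holds for all these pairs.

Recall that $\dim L_u\le2$. Choose $v\in x^\perp$ that is not orthogonal to all of $\pi_2\cX$ and satisfies $L_u\cap v^\perp=Kx$. Choose two coordinates on which $\cB_v$ has rank two. Since $d\ge3$, there is a nonzero $X'\in T$ with $X'v=0$ such that $\theta_{X'}$ vanishes in these two coordinates. The row space of $X'$ contains $x\tp$. This is clear if $u'\notin Ku$, and otherwise $X'=u{x''}\tp$ with $x''\in L_u\cap v^\perp$. By Lemma~\ref{lem:general}(c), $\theta_{X'}$ is injective on $\cB_v$. Thus $\theta_{X'}\cB_v$ has dimension $m$ and vanishes in the two coordinates, so the left side of \eqref{eq:growth} is at least $m+2$. This contradicts $\eps\le1$.
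\end{proof}

\section{The lower bound}\label{sec:proof}

We use the following fact about multidegrees \cite[Theorem~A]{CCLMZ20}. Let $H_1,H_2$ be the hyperplane classes of the two factors, and let $\cX$ be irreducible of dimension $d$. Then $\delta_k=H_1^kH_2^{d-k}[\cX]$ is nonnegative, and it is positive exactly when $k\le\dim\pi_1\cX$ and $d-k\le\dim\pi_2\cX$.

\begin{proposition}\label{prop:kinds}
Let $\cX$ be a wide stratum for which $|N|$ is maximal. Then $d\le4$. If $d\ge3$, then after a change of bases $\cX$ is as in Lemma~\ref{lem:block}, \ref{lem:flag} or~\ref{lem:finite}.
\end{proposition}

\begin{proof}
No $a_t$ with $t\notin N$ vanishes on a wide subvariety of $\cX$, since that subvariety would lie in a wide stratum with larger $N$. There is at least one $t\notin N$.

Suppose $d\ge5$, and let $k=\min(d_1,d-3)\ge2$. The divisor of $a_t$ on $\cX$ has intersection number $\delta_k+\delta_{k+1}$ with $H_1^kH_2^{d-1-k}$. If $k=d_1$ then $\delta_k>0$, and otherwise $\delta_{k+1}=\delta_{d-2}>0$. So one component of the divisor has projections of dimensions at least $k\ge2$ and $d-1-k\ge2$, a contradiction. From now on let $d\in\{3,4\}$.

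For $t\notin N$ and general $u\in\pi_1\cX$ let $L_u^t=\{x'\in L_u:{x'}\tp A_tu=0\}$. These hyperplanes of $L_u$ have intersection zero, since a nonzero matrix has nonempty support. If $d>d_1$, the sets $\{u\}\times\PP(L_u^t)$ sweep out an irreducible subvariety that dominates $\pi_1\cX$. It is not wide, so
\begin{equation}\label{eq:sweep}
\text{for each $t\notin N$, the spaces $\PP(L_u^t)$ sweep out a variety of dimension at most one.}
\end{equation}
We distinguish cases by the fibre dimensions $d-d_1$ and $d-d_2$, which are at most $2$.

\emph{One of them is $2$}, say $d-d_1$. By \eqref{eq:sweep} the lines $\PP(L_u^t)$ do not depend on $u$. They span $\PP(L_u)$, so $\cX$ is the product of the surface $\pi_1\cX$ and a plane. The general fibre of $\pi_2$ is linear, so $\cX=\PP^2\times\PP^2$. Each $a_t$ vanishes on the product of $\PP^2$ and a line, and so has rank at most one on $\cX$. Lemma~\ref{lem:block} applies.

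\emph{One is $0$ and the other is at most $1$.} This is the situation of Lemma~\ref{lem:finite}.

\emph{Both are $1$.} Let $\cL$ be the closure of the family of lines $\PP(L_u)$ in the Grassmannian. The general line joins two points $\PP(L_u^s)$ and $\PP(L_u^t)$, so $\dim\cL\le2$ by \eqref{eq:sweep}. The lines cover $\pi_2\cX$, so $\dim\cL\ge d-2$.

Suppose $\dim\cL=d-2$, and let $(u,x)$ be general. Then $x$ lies on only finitely many lines of $\cL$. Hence $L_{u'}=L_u$ for general $u'$ on the line $\ell$ that is the fibre over $x$, and $\ell\times\PP(L_u)\subseteq\cX$. If $a_t$ had rank two on this product, the points $\PP(L_{u'}^t)$ with $u'\in\ell$ would be dense in $\PP(L_u)$. The general point $x$ would then lie in the variety of \eqref{eq:sweep}, which is impossible. So Lemma~\ref{lem:block} applies. The same holds if the family of fibres of $\pi_2$ has dimension $d-2$.

Otherwise $d=3$ and both families have dimension $2$. An irreducible surface that contains a two-dimensional family of lines is a plane, so $\cX$ is a divisor in $\PP^2\times\PP^2$. As $\cX$ is a stratum, some $a_t$ with $t\in N$ restricts to a nonzero $3\times3$ matrix on this product. This matrix is invertible because $\dim\cL=2$, and we may assume that it is $I$. Then $\cX=\{x\tp u=0\}$.

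Let $A$ be the $3\times3$ block of some $A_t$ with $t\notin N$. It is not scalar. If $A-\lambda I$ had rank at least two for all $\lambda$, then $A$ would have at most three left eigenvectors up to scaling. For general $u$, the solution $x$ of $x\tp u=x\tp Au=0$ is then none of them, so it determines $u$. This contradicts \eqref{eq:sweep}. Hence Lemma~\ref{lem:flag} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
For $m=1$ the rank is $ln\ge2(l+n)-4$. Let $m\ge2$ and take $\cX$ as in Proposition~\ref{prop:kinds}. If $d=2$, then $\eps+\eta\ge0$ by Lemmas~\ref{lem:general} and~\ref{lem:eta}. If $d\in\{3,4\}$, then $\eps+\eta\ge d-2$ by Section~\ref{sec:kinds}. Now \eqref{eq:count} gives $r\ge(l+n)m+l+n-4$.
\end{proof}

\section{An algorithm from the Leibniz rule}\label{sec:upper}

\begin{proposition}\label{prop:upper}
Let $K$ be infinite, let $l,n,D\ge1$, and let $m=\binom{D+ln-1}{ln-1}$. Then
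\[
R_K(\mm{l,n,m})\le(l+n)m+\frac{n(ln-1)}{D+1}\,m .
\]
\end{proposition}

\begin{proof}
Let $P_k$ be the space of forms of degree $k$ in variables $w_{pq}$, where $1\le p\le l$ and $1\le q\le n$. Then $\dim P_D=m$, and we identify the rows of $Y$ with forms $y_1,\dots,y_n\in P_D$. Put $\lambda_X=\sum_{p,q}X_{pq}w_{pq}$ and $\partial_{pq}=\partial/\partial w_{pq}$. By the Leibniz rule, row $p$ of $XY$ is
\[
\sum_{q}X_{pq}y_q=\sum_{q}\partial_{pq}(\lambda_Xy_q)-\lambda_X\sum_{q}\partial_{pq}y_q .
\]
Apart from linear operations we therefore need only the $n$ products $\lambda_Xy_q\in P_{D+1}$ and the $l$ products $\lambda_X\sum_q\partial_{pq}y_q\in P_D$. Since $K$ is infinite, the dual of $P_k$ has a basis of evaluations at points. By interpolation, a product that lies in $P_k$ costs $\dim P_k$ multiplications. The total is $n\dim P_{D+1}+lm$, and $\dim P_{D+1}=m(D+ln)/(D+1)$.
\end{proof}

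\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Given $m$, take the least $D\ge1$ with $\dim P_D\ge m$. Then $D$ has order $m^{1/(ln-1)}$ and $\dim P_D=m+O(m/D)$. Proposition~\ref{prop:upper} gives the upper bound, and part (a) the lower bound.
\end{proof}

\section{Finite fields}\label{sec:finite}

The algorithm above needs more and more distinct first factors as $m$ grows. Over a finite field they are forced to repeat.

\begin{proposition}\label{prop:finite}
Let $K$ be finite and $l,n\ge3$. Let $s$ be the sum of $\rk A-1$ over the nonzero $A\in K^{n\times l}$, taken up to scaling. Then
\[
R_K(\mm{l,n,m})\ge\Bigl(l+n+\frac{ln-l-n}{s+1}\Bigr)m .
\]
\end{proposition}

\begin{proof}
Consider a decomposition of length $r=(l+n)m+\Delta$, and let $A$ have rank at least two. Over the algebraic closure the hypersurface $x\tp Au=0$ is irreducible and projects onto both factors. If a nonzero multiple of $A$ is a first factor, this hypersurface is a wide stratum with $i=j=0$. Then \eqref{eq:Omega} and $\eps\ge0$ give $|N|\le\Delta$. So at most $\Delta$ first factors are nonzero multiples of $A$. By Lemma~\ref{lem:split}, $lnm\le r+s\Delta$.
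\end{proof}

Over $\F_2$ there are $294$ matrices of size $3\times3$ and rank two, and $168$ of rank three, so $s=630$ for $l=n=3$. The next proposition completes the proof of Theorem~\ref{thm:main}(c), and hence of Corollary~\ref{cor:fields}. For large $n$ it gives a gap of about nine percent between $\F_2$ and the infinite fields.

\begin{proposition}
For $n\ge3$ we have $R_{\F_2}(\mm{n,n,m})\ge\frac{24}{11}(1-2^{-n})\,nm$.
\end{proposition}

\begin{proof}
Over $\F_2$ a decomposition gives $XY=\sum_{t\in\supp X}b_t(Y)C_t$. For invertible $X$ it follows that the matrix
\[
\Gamma(X)=\bigl(b_s(X^{-1}C_t)\bigr)_{s,t\in\supp X}
\]
is idempotent of rank $nm$. Hence $I+\Gamma(X)$ has rank $|\supp X|-nm$. Suppose that $X_1^{-1}+X_2^{-1}+X_3^{-1}=0$, and let $J$ be the intersection of the three supports. The $J\times J$ submatrices of the three matrices $I+\Gamma(X_k)$ add up to $I$. Therefore
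\begin{equation}\label{eq:three}
|\supp X_1|+|\supp X_2|+|\supp X_3|-|J|\ge3nm .
\end{equation}
Embed $\F_{2^n}$ in the $n\times n$ matrices and choose $\xi\in\F_{2^n}$ with $\xi^4\ne\xi$. For $g\in\F_{2^n}^\times$ we apply \eqref{eq:three} to $X_1=g$, $X_2=g/\xi$ and $X_3=g/(1+\xi)$. The elements $1$, $1/\xi$ and $1/(1+\xi)$ are linearly independent over $\F_2$. So, unless $a_t$ vanishes on $\F_{2^n}$, the triple $(a_t(X_1),a_t(X_2),a_t(X_3))$ is uniformly distributed in $\F_2^3$ as $g$ runs through $\F_{2^n}$. The average contribution of each term to the left side of \eqref{eq:three} is thus at most $\frac32-\frac18=\frac{11}8$. Summing over $g$ gives $\frac{11}{8}\,2^nr\ge3(2^n-1)nm$.
\end{proof}

\section{Remarks}\label{sec:remarks}

Proposition~\ref{prop:upper} also applies when $l=2$. With the lower bound of \cite{JY26} it gives $R_K(\mm{2,n,m})=(n+2)m+o(m)$ for $n\ge4$ and $K$ infinite. For $l=n=2$ the leading coefficient is $7/2$ \cite{HK71,Shi26}. Over infinite fields the limit of $R_K(\mm{l,n,m})/m$ is therefore known for all pairs except $\{l,n\}=\{2,3\}$, where it lies between $24/5$ and $5$. For $l,n\ge3$ we do not know its value over any finite field.

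Our estimates separate $\F_2$ from $\mathbb Q$ only for very large $m$. The least $m$ with $R_{\F_2}(\mm{3,3,m})\ne R_{\mathbb Q}(\mm{3,3,m})$ is unknown. By \cite{Tom26}, the two ranks differ at $m=3$ if and only if $3\times3$ matrices can be multiplied over $\mathbb Q$ with fewer than $23$ multiplications.

\end{document}
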